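\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem*{main-theorem}{Main Theorem}
\newtheorem*{thom-seb}{Thom--Sebastiani Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
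\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Tensor Factors of Derived Categories]{Tensor factors of derived
categories and sums of two potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Suppose the dg category of matrix factorizations of an isolated singularity
  \(W\) is a tensor product of two arbitrary dg categories. We show that both
  factors are categories of matrix factorizations and that \(W\) is, stably, the
  sum of their potentials. By the same method, every tensor factorization of the
  derived category of a Fano or canonically polarized variety comes from a
  product decomposition of the variety. We also show there is no nontrivial
  factorization for strict Calabi--Yau varieties, irreducible symplectic
  varieties, or varieties of general type which are not birational to a product.
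\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Tensor products in algebraic geometry}

Let \(\cD(X)\) be the dg derived category of a smooth projective variety \(X\).
There are two basic ways to build such a category from smaller ones. One is
additive, by a semi-orthogonal decomposition. The other is multiplicative, by a
tensor product, and its model is the K\"unneth formula
\[
  \cD(X_1\times X_2)\simeq\cD(X_1)\otimes\cD(X_2).
\]

The additive operation quickly leaves geometry: a semi-orthogonal component of
\(\cD(X)\) need not be the derived category of any space. We ask whether the
multiplicative one does too. That is, if \(\cD(X)\simeq\cA\otimes\cB\) for
abstract dg categories \(\cA\) and \(\cB\), must the factors be geometric?

\subsection{The Thom--Sebastiani Theorem}

Let \(k\) be an algebraically closed field of characteristic zero. By a
\textit{potential} we mean a power series \(W\in k[[z_1,\ldots,z_n]]\) of order
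at least two with an isolated critical point. We allow \(n=0\). Write \(\MF(W)\)
for the idempotent complete \(\mathbb{Z}/2\)-graded dg category of matrix
factorizations of \(W\). If \(f(x)\) and \(g(y)\) are potentials in disjoint
variables, their sum is \(f\oplus g=f(x)+g(y)\). The analogue of the K\"unneth
formula is the following.

\begin{thom-seb}[{\cite[\S 6]{dyckerhoff}, \cite[Theorem 4.1.3]{preygel}}]
  The external tensor product is an equivalence
  \[
    \MF(f)\otimes\MF(g)\simeq\MF(f\oplus g).
  \]
\end{thom-seb}

There is also a graded version \cite{bfk}. For forms \(f,g\) of degree \(d\) it
reads
\[
  \mathrm{HMF}^{gr}(f)\otimes\mathrm{HMF}^{gr}(g)\simeq
  \mathrm{HMF}^{gr,\mu_d}(f\oplus g).
\]

\subsection{Recognizing a sum of two potentials}
\label{ssec:recognizing}

The graded version is the starting point of Lim's work \cite{lim}. Suppose \(f\)
and \(g\) define smooth hypersurfaces in \(\mathbb{P}^{m-1}\) and
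\(\mathbb{P}^{n-1}\), and let \(X=V(f\oplus g)\). Lim finds a semi-orthogonal
decomposition of \(\cD[X/\mu_d]\) into geometric pieces. If \(d=m+n\), then by
Orlov's theorem \cite{orlov} the whole category is a tensor product:
\[
  \cD[X/\mu_d]\simeq\mathrm{HMF}^{gr}(f)\otimes\mathrm{HMF}^{gr}(g).
\]
For \((m,n)=(2,3)\), the factors are fractional Calabi--Yau categories of
dimensions \(6/5\) and \(9/5\). So the derived category of an orbifold can have
tensor factors which are not derived categories of spaces.

The closest earlier results we know are of two kinds. The first are
reconstruction theorems. Bondal and Orlov \cite{bondal-orlov} recover \(X\) from
\(\cD(X)\) when \(\omega_X^{\pm1}\) is ample, and Hua and Keller
\cite{hua-keller} recover an isolated hypersurface singularity from its
dimension and its dg singularity category. These theorems compare two
categories which are both known to be geometric. The second kind detect a sum of
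homogeneous potentials from the Jacobian ideal \cite{wang,fedorchuk}. Neither
kind describes an abstract tensor factor.

\subsection{Main result}

Call a dg category \textit{prime} if in each of its tensor factorizations one
factor is the unit \(\cD(k)\).

\begin{main-theorem}
  Let \(\cA\) and \(\cB\) be dg categories, \(W\) a potential, and \(X\) a
  smooth, connected, projective variety.
  \begin{enumerate}[(i)]
    \item If \(\MF(W)\simeq\cA\otimes\cB\) as \(\mathbb{Z}/2\)-graded dg
      categories, then there are potentials \(f\) and \(g\) with
      \[
        \cA\simeq\MF(f),\qquad\cB\simeq\MF(g).
      \]
      After a change of coordinates, \(f\oplus g\) is \(W\) or
      \(W\oplus z^2\oplus w^2\).
    \item If \(\cD(X)\simeq\cA\otimes\cB\) and \(\omega_X\) or
      \(\omega_X^{-1}\) is ample, then \(X\cong X_1\times X_2\) with
      \[
        \cA\simeq\cD(X_1),\qquad\cB\simeq\cD(X_2).
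      \]
    \item If \(X\) is of general type and is not birational to a product of two
      varieties of positive dimension, then \(\cD(X)\) is prime.
    \item If \(k=\mathbb{C}\) and \(X\) is strict Calabi--Yau or irreducible
      symplectic, then \(\cD(X)\) is prime.
  \end{enumerate}
\end{main-theorem}

Parts (i) and (ii) are converses to the Thom--Sebastiani theorem and the
K\"unneth formula, and they have a common proof. A factorization of the category
factors a commutative ring, namely the Milnor algebra or the (anti)canonical
ring, and this splits \(W\) or \(X\). We then have two factorizations of one
category. To compare them, we note that they share certain Koszul functors, and
we apply the Krull--Schmidt theorem to the kernels of these functors.

The Main Theorem does not answer our question for all varieties. In particular,
we do not determine the tensor factors of a product of Calabi--Yau varieties.

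\subsection{Outline of paper}

Section \ref{sec:prelims} collects what we need about tensor products of dg
categories. In Section \ref{sec:koszul} we prove the criterion which compares
two factorizations. Section \ref{sec:potential} is commutative algebra and
produces the splitting of \(W\). Part (i) is proved in Section \ref{sec:mf}, and
parts (ii) and (iii) in Section \ref{sec:varieties}. Section
\ref{sec:special-cases} treats trivial canonical bundle and then returns to
hypersurfaces.

\section{Preliminaries on Tensor Products of DG Categories}
\label{sec:prelims}

In any one statement, the dg categories are either all \(\mathbb{Z}\)-graded or
all \(\mathbb{Z}/2\)-graded. They are small and \(k\)-linear, and are taken up
to Morita equivalence. We may therefore assume they are pretriangulated and
idempotent complete. General references are \cite{keller-dg,toen}.

\subsection{Kernels and the K\"unneth formula}

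The category \(\cA\otimes\cB\) is generated by objects \(a\boxtimes b\), and
\[
  \Hom^\ast(a\boxtimes b,a'\boxtimes b')
  =\Hom^\ast(a,a')\otimes\Hom^\ast(b,b').
\]
We write \(\hom(u,v)\) for the total dimension of \(\Hom^\ast(u,v)\). A category
is \textbf{proper} if these numbers are finite, and \textbf{smooth} if its
diagonal bimodule is perfect.

\begin{lemma}
  If \(\cA\otimes\cB\) is nonzero, smooth and proper, then so are \(\cA\) and
  \(\cB\).
  \label{lem:smooth-proper}
\end{lemma}

\begin{proof}
  Fix \(0\neq b\in\cB\). The space \(\Hom^\ast(a,a')\otimes\End^\ast(b)\) is
  finite dimensional, so \(\cA\) is proper. The same holds for \(\cB\). Now
  evaluate the two \(\cB\)-variables of a bimodule over \(\cA\otimes\cB\) at
  \(b\). This preserves perfect bimodules, since \(\cB\) is proper. It takes the
  diagonal to the tensor product of the diagonal of \(\cA\) with
  \(\End^\ast(b)\). Hence \(\cA\) is smooth, and by symmetry so is \(\cB\).
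\end{proof}

From now on all categories are smooth and proper. A functor \(\cA\to\cC\) will
always mean its kernel, which is an object of \(\cA^{op}\otimes\cC\). Morphisms,
cones, and summands of functors are taken in that category. In particular,
\[
  \Hom^\ast(F\otimes G,F'\otimes G')=\Hom^\ast(F,F')\otimes\Hom^\ast(G,G').
\]
For the Hochschild cohomology \(\HH^\ast(\cA)=\End^\ast(\id_\cA)\), this gives
an isomorphism of algebras
\[
  \HH^\ast(\cA\otimes\cB)=\HH^\ast(\cA)\otimes\HH^\ast(\cB).
\]
Each category has a Serre functor \(S\), and
\(S_{\cA\otimes\cB}=S_\cA\otimes S_\cB\). Every functor has both adjoints.

\subsection{Indecomposable objects}

Our categories have the Krull--Schmidt property. If \(u\) is indecomposable,
the homogeneous nonunits of \(\End^\ast(u)\) span a nilpotent ideal, and the
quotient is a graded division algebra. This quotient is \(k\) or, in the
\(\mathbb{Z}/2\)-graded case only, the Clifford algebra on one odd generator. We
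call \(u\) \textbf{plain} if it is indecomposable and the quotient is \(k\). A
category is \textbf{connected} if its identity functor is plain. The tensor
factors of a connected category are connected.

\begin{lemma}
  Let \(u,u'\in\cA\) and \(v,v'\in\cB\).
  \begin{enumerate}[(a)]
    \item If \(u\) is plain and \(v\) is indecomposable, then \(u\boxtimes v\)
      is indecomposable.
    \item If \(u\) and \(v\) are indecomposable and neither is plain, then
      \(u\boxtimes v\) is a sum of two plain objects.
    \item If \(v\neq0\) and \(u\boxtimes v\) is a summand of
      \(u'\boxtimes v'\), then \(u\) is a summand of a finite sum of shifts of
      \(u'\).
  \end{enumerate}
  \label{lem:ks}
\end{lemma}

\begin{proof}
  Modulo a nilpotent ideal, \(\End^\ast(u\boxtimes v)\) is the graded tensor
  product of the two division algebras. In (a) this is a graded division
  algebra, and in (b) it is \(\End(k\oplus k[1])\). For (c), apply the functor
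  \(\id\otimes\Hom(v,-)\colon\cA\otimes\cB\to\cA\).
\end{proof}

We will apply Lemma \ref{lem:ks} to kernels as well as to objects. Given a
functor \(M\colon\cB\to\cD(k)\) and an object \(b\in\cB\), we write
\(M(-)\otimes b\) for the endofunctor of \(\cB\) with kernel \(M\boxtimes b\).

\begin{lemma}
  Suppose \(\cB\) is \(\mathbb{Z}\)-graded and connected. If \(\id_\cB\) is a
  summand of some \(M(-)\otimes b\), then \(\cB\simeq\cD(k)\).
  \label{lem:unit}
\end{lemma}

\begin{proof}
  Decompose \(M\) and \(b\) into indecomposables. By Lemma \ref{lem:ks}(a), we
  may assume \(\id_\cB\cong M(-)\otimes b\). Then \(b\) generates \(\cB\), and
  \(M(b)\) is one dimensional. Since \(M\) is faithful, \(\End^\ast(b)=k\).
\end{proof}

\subsection{Matrix factorizations}

Let \(W\) be a potential in \(R=k[[z_1,\ldots,z_n]]\). Let \(\fm\) be the
maximal ideal of \(R\) and \(J\) the Jacobian ideal of \(W\). Denote by
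\(k^{stab}\) the Koszul factorization associated to the residue field.

\begin{theorem}[\cite{dyckerhoff}]
  The category \(\MF(W)\) is smooth and proper, is generated by \(k^{stab}\),
  and has Serre functor \([n]\). Moreover:
  \begin{enumerate}[(a)]
    \item multiplication by scalars is an isomorphism
      \(R/J\cong\HH^\ast(\MF(W))\);
    \item \(\End^\ast(k^{stab})\) is the Clifford algebra of the quadratic part
      of \(W\);
    \item the map \(k^{stab}\to k\) induces a quasi-isomorphism on
      \(\Hom_R(E,-)\) for every matrix factorization \(E\).
  \end{enumerate}
  \label{thm:dyckerhoff}
\end{theorem}

Thus \(\MF(W)\) is connected, and \(k^{stab}\) is plain if \(W\in\fm^3\). Set
\(\cQ=\MF(z^2)\). Its generator is indecomposable but not plain, and
\(\cQ\otimes\cQ\simeq\cD(k)\).

\section{Koszul Functors and the Comparison of Factorizations}
\label{sec:koszul}

\subsection{Punctual functors}

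\begin{definition}
  An endofunctor \(K\) of \(\cC\) is \textbf{punctual} if it is nonzero and
  \[
    K\cong\bigoplus_{i=1}^r M_i(-)\otimes p_i,
  \]
  where each \(p_i\) is plain and \(S_\cC(p_i)\) is a shift of \(p_i\).
\end{definition}

The two examples we need come from Koszul complexes. For a sequence \(s\) of
functions, or of sections of a line bundle, write \(\cK(s)\) for its Koszul
complex.

\begin{lemma}
  The following functors are punctual.
  \begin{enumerate}[(a)]
    \item The functor \(-\otimes\cK(s)\) on \(\cD(X)\), where \(s\) consists of
      \(\dim X\) sections which cut out a nonempty, reduced, finite scheme.
    \item The functor \(-\otimes_R\cK(z_1,\ldots,z_n)\) on \(\MF(W)\), where
      \(W\in\fm^3\).
  \end{enumerate}
  \label{lem:punctual}
\end{lemma}

\begin{proof}
  In (a) the kernel is a finite sum of sheaves \(\cO_{(x,x)}\). For (b), let
  \(E\) be a matrix factorization, so that \(E/\fm E\) is a finite dimensional
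  complex. There are maps
  \[
    E\otimes_R\cK(z)\longrightarrow E/\fm E\longleftarrow
    (E/\fm E)\otimes_k k^{stab}
  \]
  which are dg natural in \(E\). Both induce quasi-isomorphisms on
  \(\Hom_R(E',-)\) for each matrix factorization \(E'\). For the first map this
  is because \(\cK(z)\to k\) is a finite resolution, and for the second it is
  Theorem \ref{thm:dyckerhoff}(c). So the two outer functors have isomorphic
  kernels.
\end{proof}

\subsection{The comparison theorem}

\begin{theorem}
  Let \(\Theta\colon\cA\otimes\cB\to\cC_1\otimes\cC_2\) be an equivalence of
  connected categories. Suppose there are endofunctors \(K_\cA,K_\cB\) of
  \(\cA,\cB\) and punctual endofunctors \(K_1,K_2\) of \(\cC_1,\cC_2\) with
  \[
    \Theta\circ(K_\cA\otimes\id)\cong(K_1\otimes\id)\circ\Theta,\qquad
    \Theta\circ(\id\otimes K_\cB)\cong(\id\otimes K_2)\circ\Theta.
  \]
  Suppose also that some object in the image of \(K_\cA\) has a plain summand.
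  Then \(\cA\simeq\cC_1\) and \(\cB\simeq\cC_2\).
  \label{thm:comparison}
\end{theorem}

The functors \(K_\cA\) and \(K_\cB\) are nonzero because \(K_1\) and \(K_2\)
are. So the last hypothesis is automatic in the \(\mathbb{Z}\)-graded case.

\begin{proof}
  We first construct the functors. Choose \(b'\in\cB\) with
  \(K_\cB(b')\neq0\), and let \(b\) be an indecomposable summand of
  \(K_\cB(b')\). Write \(K_2=\bigoplus_i M_i(-)\otimes q_i\) as in the
  definition. As functors on \(\cA\),
  \[
    \Theta(-\boxtimes K_\cB(b'))\cong(\id\otimes K_2)\,\Theta(-\boxtimes b')
    \cong\bigoplus_i F_i(-)\boxtimes q_i,
  \]
  where \(F_i=(\id\otimes M_i)\,\Theta(-\boxtimes b')\) is a functor
  \(\cA\to\cC_1\). The functor \(\Theta(-\boxtimes b)\) is a summand of the left
  side. It is indecomposable by Lemma \ref{lem:ks}(a), since \(\id_\cA\) is
  plain. By the same lemma, the indecomposable summands of the right side are
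  the functors \(F(-)\boxtimes q_i\), where \(F\) is an indecomposable summand
  of \(F_i\). Hence
  \begin{equation}
    \Theta(-\boxtimes b)\cong F(-)\boxtimes p_2
    \label{eq:F}
  \end{equation}
  for some \(F\colon\cA\to\cC_1\) and some \(p_2\) among the \(q_i\).

  Let \(a\) be the plain summand in the hypothesis. The same argument gives
  \begin{equation}
    \Theta(a\boxtimes-)\cong p_1\boxtimes G(-)
    \label{eq:G}
  \end{equation}
  for some \(G\colon\cB\to\cC_2\). Both \(p_1\) and \(p_2\) are plain and are
  fixed by the Serre functor up to a shift.

  Evaluating \eqref{eq:F} at \(a\) and \eqref{eq:G} at \(b\), we get
  \[
    F(a)\boxtimes p_2\cong\Theta(a\boxtimes b)\cong p_1\boxtimes G(b).
  \]
  The middle object is indecomposable because \(a\) is plain. So \(F(a)\) is
  indecomposable, and by Lemma \ref{lem:ks}(c) it is a shift of \(p_1\). Thus,
  up to a shift,
  \begin{equation}
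    \Theta(a\boxtimes b)\cong p_1\boxtimes p_2.
    \label{eq:points}
  \end{equation}

  Next we show \(F\) and \(G\) are fully-faithful. The left side of \eqref{eq:F}
  is injective on \(\Hom^\ast\), and so \(F\) is too. Taking dimensions in
  \eqref{eq:F} gives
  \begin{equation}
    \hom(u,v)\hom(b,b)=\hom(Fu,Fv)\hom(p_2,p_2)
    \label{eq:dimensions}
  \end{equation}
  for all \(u,v\in\cA\). It follows that \(\hom(b,b)\geq\hom(p_2,p_2)\). In the
  same way, \(\hom(a,a)\geq\hom(p_1,p_1)\). But \eqref{eq:points} gives
  \[
    \hom(a,a)\hom(b,b)=\hom(p_1,p_1)\hom(p_2,p_2),
  \]
  so both inequalities are equalities. By \eqref{eq:dimensions}, \(F\) is
  fully-faithful, and likewise so is \(G\).

  It remains to prove essential surjectivity. By \eqref{eq:points}, the object
  \(S_\cA(a)\boxtimes S_\cB(b)\) is a shift of \(a\boxtimes b\). Lemma
  \ref{lem:ks}(c) shows that \(S_\cB(b)\) is a shift of \(b\). Applying the
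  Serre functor to \eqref{eq:F}, we find that
  \(S_{\cC_1}(Fu)\boxtimes p_2\) is a shift of \(F(S_\cA u)\boxtimes p_2\). The
  image \(\mathcal{I}\) of \(F\) is admissible, and by Lemma \ref{lem:ks}(c) it
  is preserved by \(S_{\cC_1}\). Serre duality now shows that the decomposition
  \(\cC_1=\langle\mathcal{I},{}^\perp\mathcal{I}\rangle\) is orthogonal, as in
  Bridgeland's criterion \cite{bridgeland}. Since \(\cC_1\) is connected,
  \(\mathcal{I}=\cC_1\). The argument for \(G\) is the same.
\end{proof}

\section{Splitting the Potential}
\label{sec:potential}

\subsection{The path method}

We use the following formal version of the classical method of Moser and
Tougeron. Set \(R_t=k[t][[z_1,\ldots,z_n]]\).

\begin{lemma}
  Let \(W_0,r\in R\) and let \(\xi=\sum\xi_i\,\partial/\partial z_i\) with
  \(\xi_i\in\fm^2R_t\). Suppose \(\xi(W_0+tr)=-r\). Then there is an
  automorphism \(\varphi\) of \(R\) with \(\varphi(W_0+r)=W_0\), such that for
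  every ideal \(\mathfrak{c}\subset R\):
  \begin{enumerate}[(a)]
    \item if \(\xi(\mathfrak{c})\subset\mathfrak{c}R_t\), then
      \(\varphi(\mathfrak{c})=\mathfrak{c}\);
    \item if all \(\xi_i\) lie in \(\mathfrak{c}R_t\), then
      \(\varphi\equiv\id\) modulo \(\mathfrak{c}\).
  \end{enumerate}
  \label{lem:path}
\end{lemma}

\begin{proof}
  The derivation \(\delta=\partial_t+\xi\) kills \(W_0+tr\). It is locally
  nilpotent modulo each power of \(\fm\), since \(\xi\) raises the
  \(\fm\)-adic order. So \(\exp(\delta)\) is an automorphism of \(R_t\) which
  fixes \(W_0+tr\) and sends \(t\) to \(t+1\). Define \(\varphi\) by restricting
  \(\exp(\delta)\) to \(R\) and then setting \(t=0\). It is the identity modulo
  \(\fm^2\), hence an automorphism, and it has the stated properties.
\end{proof}

\subsection{From the Milnor algebra to the potential}

\begin{proposition}
  Let \(W\in\fm^3\) be a potential. Suppose \(R/J=A\otimes B\) for subalgebras
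  \(A,B\), and that the class of \(W\) lies in \(A+B\). Then there are
  coordinates \(x=(x_i)\), \(y=(y_j)\) on \(R\) such that
  \[
    W=f(x)+g(y).
  \]
  Moreover, the ideals \((x)\) and \((y)\) have minimal systems of generators
  whose classes in \(R/J\) lie in \(A\) and in \(B\), respectively.
  \label{prop:splitting}
\end{proposition}

\begin{proof}
  Lift minimal generators of the maximal ideals of \(A\) and \(B\) to sequences
  \(x\) and \(y\) in \(R\). These are coordinates, since \(J\subset\fm^2\). Write
  \(A=k[[x]]/\fa\) and \(B=k[[y]]/\fb\). Then \(J=\fa R+\fb R\) and
  \begin{equation}
    J/J^2=(\fa/\fa^2\otimes B)\oplus(A\otimes\fb/\fb^2).
    \label{eq:conormal}
  \end{equation}
  In particular, the minimal numbers of generators of \(\fa\) and \(\fb\) add up
  to \(n\). So each is generated by a system of parameters.

  We first observe that
  \begin{equation}
    \text{if \(p\in\fa\) and all partial derivatives of \(p\) lie in \(\fa\),
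    then \(p\in(x)\fa\).}
    \label{eq:claim}
  \end{equation}
  Otherwise \(p\) belongs to a system of parameters generating \(\fa\). The
  other parameters cut out a curve. Let \(\gamma\colon k[[x]]\to k[[\tau]]\) be
  a branch of it, and let \(e\) be the order of \(\gamma(p)\), so that
  \(0<e<\infty\). Every element of \(\gamma(\fa)\) has order at least \(e\). By
  the chain rule, so does the derivative of \(\gamma(p)\). This is impossible in
  characteristic zero.

  By hypothesis \(W=u(x)+v(y)+w\) with \(w\in J\). Choose bases
  \(\{1,\alpha_j\}\) of \(A\) and \(\{1,\beta_i\}\) of \(B\), represented by
  series \(\alpha_j(x)\) and \(\beta_i(y)\) without constant term. Expand \(w\)
  using \eqref{eq:conormal}, and absorb the coefficients of \(1\) into \(u\) and
  \(v\). This gives
  \[
    W=f(x)+g(y)+r+r_0,\qquad r=\sum_i p_i\beta_i+\sum_j\alpha_jq_j,
  \]
  with \(p_i\in\fa\), \(q_j\in\fb\), \(r_0\in J^2\), and \(f(0)=g(0)=0\).
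  Differentiating with respect to \(x_l\) and reducing modulo \(J\), we get
  \[
    0=\frac{\partial f}{\partial x_l}\otimes1
    +\sum_i\frac{\partial p_i}{\partial x_l}\otimes\beta_i
  \]
  in \(A\otimes B\). So the partial derivatives of \(f\) and of the \(p_i\) lie
  in \(\fa\), and \eqref{eq:claim} gives \(p_i\in(x)\fa\). The same statements
  hold for \(g\) and the \(q_j\).

  It follows that all partial derivatives of \(r\) and \(r_0\) lie in
  \(\fm J\). By Nakayama's lemma, the partial derivatives of \(f\) generate
  \(\fa\), those of \(g\) generate \(\fb\), and those of \(f+g+r+tr_0\) generate
  \(JR_t\).

  We remove \(r_0\). Since \(r_0\in J^2\), we can solve
  \(\xi(f+g+r+tr_0)=-r_0\) with all \(\xi_i\in JR_t\). By Lemma
  \ref{lem:path}(b), after changing the lifts \(x,y\) by elements of \(J\), we
  have \(W=f+g+r\).

  We now remove \(r\). Let \(I=(x)\fa R+(y)\fb R\) and \(W_t=f+g+tr\). From the
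  formula for \(r\),
  \[
    r\in\fm I,\qquad\frac{\partial r}{\partial x_l}\in(y)J,\qquad
    \frac{\partial r}{\partial y_l}\in(x)J.
  \]
  Since \((x)(y)J\subset\fm I\), Nakayama's lemma gives
  \[
    (x)\cdot\Big(\frac{\partial W_t}{\partial x_l}\Big)_l
    +(y)\cdot\Big(\frac{\partial W_t}{\partial y_l}\Big)_l=IR_t.
  \]
  So we can solve \(\xi(W_t)=-r\) with \(\xi(x_l)\in\fm(x)R_t\) and
  \(\xi(y_l)\in\fm(y)R_t\). By Lemma \ref{lem:path}(a), there is an automorphism
  \(\varphi\) which preserves the ideals \((x)\) and \((y)\) and has
  \(\varphi(W)=f+g\). The required coordinates are \(\varphi^{-1}(x)\) and
  \(\varphi^{-1}(y)\), and the required generators are \(x\) and \(y\).
\end{proof}

\section{Factors of \(\MF(W)\)}
\label{sec:mf}

\subsection{The class of the potential}

\begin{lemma}
  Suppose \(\MF(W)\simeq\cA\otimes\cB\). Then the class of \(W\) in
  \(R/J=\HH^\ast(\cA)\otimes\HH^\ast(\cB)\) lies in
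  \(\HH^\ast(\cA)+\HH^\ast(\cB)\).
  \label{lem:class}
\end{lemma}

\begin{proof}
  The differential \(d\) of a \(\mathbb{Z}/2\)-graded dg category \(\cC\) is an
  odd derivation with \([d,d]=0\). So it is a Hochschild cocycle with one input,
  and it defines an even class \(\kappa(\cC)\in\HH^\ast(\cC)\). Every dg functor
  commutes with \(d\). Hence \(\kappa\) is preserved by the restriction maps
  which give the Morita invariance of Hochschild cohomology \cite{keller-hh}.

  The class of a derivation is the self-extension of the diagonal bimodule
  obtained by deforming the left action to first order along that derivation.
  The differential of a tensor product is \(d\otimes1+1\otimes d\), and so
  \[
    \kappa(\cA\otimes\cB)=\kappa(\cA)\otimes1+1\otimes\kappa(\cB).
  \]

  On matrix factorizations \((E,D_E)\) we have \(d=[D,-]\). The assignment
  \(E\mapsto D_E\) is an odd Hochschild cochain with no inputs. Up to signs, its
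  coboundary has the two components \([D,D]=2W\) and \([D,-]=d\). Thus
  \(\kappa(\MF(W))\) is the class of \(\pm2W\).
\end{proof}

\subsection{Identifying the factors}

\begin{proof}[Proof of Main Theorem (i)]
  By Lemma \ref{lem:smooth-proper}, \(\cA\) and \(\cB\) are smooth and proper.
  Assume first that \(W\in\fm^3\). By Lemma \ref{lem:class} we can apply
  Proposition \ref{prop:splitting} with \(A=\HH^\ast(\cA)\) and
  \(B=\HH^\ast(\cB)\). We get \(W=f(x)+g(y)\), and hence an equivalence
  \[
    \Theta\colon\cA\otimes\cB\simeq\MF(W)\simeq\MF(f)\otimes\MF(g).
  \]

  Let \(x'\) be a minimal system of generators of \((x)\) with classes in \(A\).
  Each class is a morphism \(\id_\cA\to\id_\cA\). Let \(K_\cA\) be the composite
  of their cones. On \(\MF(W)\), the functor \(K_\cA\otimes\id\) is
  \(-\otimes_R\cK(x')\). The complexes \(\cK(x')\) and \(\cK(x)\) are
  isomorphic, since \(x'\) and \(x\) minimally generate the same ideal. So
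  \(\Theta\) carries \(K_\cA\otimes\id\) to \(K_1\otimes\id\), where
  \(K_1=-\otimes\cK(x)\) on \(\MF(f)\). This functor is punctual by Lemma
  \ref{lem:punctual}(b). Define \(K_\cB\) and \(K_2\) in the same way.

  If some object in the image of \(K_\cA\) has a plain summand, then Theorem
  \ref{thm:comparison} gives \(\cA\simeq\MF(f)\) and \(\cB\simeq\MF(g)\).

  If not, replace \(\cA,\cB\) by \(\cA\otimes\cQ,\cB\otimes\cQ\), and tensor
  \(K_\cA,K_\cB\) with \(\id_\cQ\). This is allowed because
  \(\cQ\otimes\cQ\simeq\cD(k)\). By Lemma \ref{lem:ks}(b) there is now a plain
  summand. Hence \(\cA\otimes\cQ\simeq\MF(f)\) and
  \(\cB\otimes\cQ\simeq\MF(g)\), that is,
  \[
    \cA\simeq\MF(f\oplus z^2),\qquad\cB\simeq\MF(g\oplus w^2).
  \]

  For general \(W\), the splitting lemma gives \(W=W_0\oplus q\), where \(W_0\)
  has order at least three and \(q\) is a nondegenerate quadratic form. Since
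  \(\MF(q)\otimes\MF(q)\simeq\cD(k)\), we have
  \(\MF(W_0)\simeq\cA\otimes(\cB\otimes\MF(q))\). Apply the case already proved
  and add \(q\) to the second potential.
\end{proof}

\begin{remark}
  The two extra squares cannot be removed from the statement, as the
  factorization \(\cD(k)\simeq\cQ\otimes\cQ\) shows.
\end{remark}

\section{Factors of \(\cD(X)\)}
\label{sec:varieties}

In this section \(X\) is a smooth, connected, projective variety of dimension
\(n\) and \(\cD(X)=\cA\otimes\cB\). Endofunctors of \(\cD(X)\) are identified
with their Fourier--Mukai kernels on \(X\times X\) \cite{toen}, with the first
factor as the source. The identity has kernel \(\cO_\Delta\), which is a simple
sheaf. So \(\cD(X)\), \(\cA\), and \(\cB\) are connected.

\subsection{Pluricanonical maps}
\label{ssec:pluricanonical}

Let \(L=\omega_X^m\), where \(m\in\mathbb{Z}\) is such that \(H^0(L)\neq0\). The
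functor \(-\otimes L\) is a shift of \(S_\cA^m\otimes S_\cB^m\). The graded
space \(\Ext^\ast(\cO_\Delta,\Delta_\ast L)\) vanishes in negative degrees and
is \(H^0(L)\) in degree zero. By the K\"unneth formula, there are shifts
\(P_\cA\) of \(S_\cA^m\) and \(P_\cB\) of \(S_\cB^m\) such that
\(P_\cA\otimes P_\cB=-\otimes L\) and
\[
  H^0(L)=V_1\otimes V_2,\qquad V_1=\Hom^0(\id,P_\cA),\quad
  V_2=\Hom^0(\id,P_\cB).
\]
Let \(Y\) be the closure of the image of the rational map defined by \(H^0(L)\).

\begin{lemma}
  There are nondegenerate subvarieties \(Y_i\subset\mathbb{P}(V_i^\vee)\) such
  that \(Y\) is \(Y_1\times Y_2\) in its Segre embedding.
  \label{lem:segre}
\end{lemma}

\begin{proof}
  Let \(R_1\) be the subalgebra of \(\bigoplus_{r\geq0}\Hom^0(\id,P_\cA^r)\)
  generated by \(V_1\), and define \(R_2\) in the same way. The homogeneous
  coordinate ring of \(Y\) is the subalgebra of \(\bigoplus_r H^0(L^r)\)
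  generated by \(V_1\otimes V_2\). By the K\"unneth formula it is the Segre
  product \(\bigoplus_r(R_1)_r\otimes(R_2)_r\).

  This ring is a commutative domain. So if \(0\neq t\in V_2\), then all powers
  of \(t\) are nonzero, and \(s\mapsto s\otimes t^{\deg s}\) embeds \(R_1\) in
  the Segre product. Hence \(R_1\) is a commutative domain, and so is \(R_2\).
  Take \(Y_i=\Proj R_i\).
\end{proof}

\begin{lemma}
  Let \(s\in V_1\) and \(t\in V_2\), and let \(U\subset X\) be the open set
  where \(s\otimes t\) does not vanish. Then the morphisms of kernels
  \[
    s\otimes1\colon\cO_\Delta\to P_\cA\otimes\id,\qquad
    1\otimes t\colon\cO_\Delta\to\id\otimes P_\cB
  \]
  are isomorphisms over \(U\times X\).
  \label{lem:local}
\end{lemma}

\begin{proof}
  Let \(x\in U\). The isomorphism \(s\otimes t\colon\cO_x\to\cO_x\otimes L\)
  factors through the map \(\cO_x\to(P_\cA\otimes\id)(\cO_x)\), which is
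  therefore a split monomorphism. Its target is indecomposable, because
  \(P_\cA\otimes\id\) is an equivalence. So it is an isomorphism. Thus the
  derived restriction of \(\Cone(s\otimes1)\) to \(\{x\}\times X\) is zero for
  every \(x\in U\). The same argument applies to \(t\).
\end{proof}

\subsection{Ample or anti-ample canonical bundle}

\begin{proof}[Proof of Main Theorem (ii)]
  Choose \(m\) so that \(L\) is very ample. By Lemma \ref{lem:segre} we have
  \(X=X_1\times X_2\) with \(X_i=Y_i\), and both factors are smooth. This gives
  an equivalence
  \[
    \Theta\colon\cA\otimes\cB\to\cD(X_1)\otimes\cD(X_2).
  \]

  The open sets of Lemma \ref{lem:local} cover \(X\). So \(P_\cA\otimes\id\) has
  kernel \(\Delta_\ast L_1\) for a line bundle \(L_1\), and the sections
  \(s\otimes1\) generate \(L_1\). The ratio of \(s\otimes1\) and \(s'\otimes1\)
  is the ratio of \(s\otimes t\) and \(s'\otimes t\). Hence the morphism defined
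  by these sections is the projection to \(X_1\). That is, \(L_1\) is the
  pullback of \(\cO_{X_1}(1)\), and \(s\otimes1\) is the pullback of the linear
  form \(s\).

  By Bertini's theorem, we can choose \(\dim X_1\) elements \(s_i\in V_1\) which
  cut out a nonempty, reduced, finite subscheme of \(X_1\). Let \(K_\cA\) be the
  composite of the functors \(\Cone(s_i\colon\id\to P_\cA)\). Then \(\Theta\)
  carries \(K_\cA\otimes\id\) to \(K_1\otimes\id\), where \(K_1\) is tensor
  product with a twist of the Koszul complex of the \(s_i\) on \(X_1\). This
  functor is punctual by Lemma \ref{lem:punctual}(a). Define \(K_\cB\) and
  \(K_2\) in the same way and apply Theorem \ref{thm:comparison}.
\end{proof}

\subsection{Big canonical or anticanonical bundle}

\begin{theorem}
  Suppose the map defined by \(H^0(L)\) is birational onto its image
  \(Y_1\times Y_2\). If \(Y_2\) is a point, then \(\cB\simeq\cD(k)\).
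  \label{thm:big}
\end{theorem}

\begin{proof}
  The space \(V_2\) is spanned by one element \(t\). Fix \(0\neq s_0\in V_1\),
  and let \(U\) be the open set where \(s_0\otimes t\neq0\). By Lemma
  \ref{lem:local}, the kernel \(\Cone(1\otimes t)\) vanishes over \(U\times X\).
  The same is then true of \((P_\cA\otimes\id)\circ\Cone(1\otimes t)\). So for
  every \(s\in V_1\), we have
  \[
    \Cone(s)\otimes\id\cong
    \Delta_\ast\Cone(s\otimes t\colon\cO_X\to L)\quad\text{over }U\times X.
  \]

  Let \(x\in U\) be a general point. Choose \(s_1,\ldots,s_n\in V_1\) so that
  the sections \(s_i\otimes t\) vanish at \(x\) and have independent
  differentials there. Let \(K\) be the composite of the functors
  \(\Cone(s_i)\). Over \(U\times X\), the kernel of \(K\otimes\id\) is the
  pushforward along \(\Delta\) of a twist of the Koszul complex of these
  sections. Hence \((x,x)\) is an isolated point of the support of
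  \(K\otimes\id\), and \(\cO_{(x,x)}\) is a summand.

  By Lemma \ref{lem:ks}(a), we have \(\cO_{(x,x)}\cong K'\otimes\id_\cB\) for an
  indecomposable summand \(K'\) of \(K\). Choose \(u\in\cA\) with
  \(a=K'(u)\neq0\). As functors on \(\cB\),
  \[
    a\boxtimes-\cong M(-)\otimes\cO_x,
  \]
  where \(M(b)\) is the derived fiber of \(u\boxtimes b\) at \(x\). Now compose
  with \(\Hom(a,-)\otimes\id\colon\cA\otimes\cB\to\cB\). We find that
  \(\id_\cB\) is a summand of \(M(-)\otimes b_0\) for some \(b_0\in\cB\), and
  Lemma \ref{lem:unit} applies.
\end{proof}

\begin{proof}[Proof of Main Theorem (iii)]
  Choose \(m>0\) so that \(X\) is birational to \(Y=Y_1\times Y_2\). By
  hypothesis one of the \(Y_i\) is a point, and Theorem \ref{thm:big} applies.
\end{proof}

\section{Special Cases}
\label{sec:special-cases}

When \(\omega_X\) is trivial, the pluricanonical maps give no information and we
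use Hochschild cohomology instead. In this section \(k=\mathbb{C}\).

\subsection{Trivial canonical bundle}

Suppose \(\omega_X\cong\cO_X\) and \(\cD(X)=\cA\otimes\cB\). Then
\(S_\cA\otimes S_\cB=[n]\). By Lemma \ref{lem:ks}(c), we have \(S_\cA=[a]\) and
\(S_\cB=[b]\) for integers with \(a+b=n\).

Set \(A=\HH^\ast(\cA)\), \(B=\HH^\ast(\cB)\), and \(H=A\otimes B\). By
\cite{kontsevich,calaque-vdb}, there is an isomorphism of graded algebras
\[
  H\cong\bigoplus_{p,q}H^q(\Lambda^pT_X).
\]
So \(A\) and \(B\) are nonnegatively graded, with \(A^0=B^0=k\). By Serre
duality in \(\cA^{op}\otimes\cA\), the algebra \(A\) satisfies Poincar\'e
duality with top degree \(2a\). Likewise \(B\) has top degree \(2b\). In
particular, \(a,b\geq0\).

\begin{lemma}
  If \(b=0\), then \(\cB\simeq\cD(k)\).
  \label{lem:cy-zero}
\end{lemma}

\begin{proof}
  Let \(0\neq u\in\cB\). The evaluation map \(\Hom(u,-)\otimes u\to\id_\cB\) is
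  nonzero. The Serre functor of \(\cB^{op}\otimes\cB\) is trivial, so there is a
  map in the other direction such that the composite is a nonzero element of
  \(B^0=k\). Now apply Lemma \ref{lem:unit}.
\end{proof}

\begin{proof}[Proof of Main Theorem (iv)]
  By Lemma \ref{lem:cy-zero}, it is enough to rule out \(a,b>0\). Assume this
  holds, so that \(n\geq2\).

  Suppose \(X\) is strict Calabi--Yau, i.e.\ \(H^i(\cO_X)=0\) for \(0<i<n\). Let
  \(\sigma\) span \(H^n(\cO_X)\) and let \(\tau\) span \(H^0(\Lambda^nT_X)\).
  Then \(\sigma\tau\neq0\), and both classes are annihilated by every element of
  \(H\) of degree strictly between \(0\) and \(n\).

  The top class of \(A\) is a multiple of every nonzero homogeneous element of
  \(A\). So the annihilator of \(A^{>0}\) in \(H\) is \(A^{2a}\otimes B\), which
  has square zero. Hence \(A^{>0}\) does not annihilate both \(\sigma\) and
  \(\tau\). This forces \(2a\geq n\), and by symmetry \(2a=2b=n\). If
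  \(A^i\neq0\) for some \(0<i<n\), then \(A^n=A^iA^{n-i}\), and again \(A^{>0}\)
  would annihilate both classes. So \(\dim A=\dim B=2\). But
  \[
    \dim H=\sum_{p,q}h^{p,q}(X)\geq(n+1)+2>4,
  \]
  a contradiction.

  Suppose \(X\) is irreducible symplectic. The symplectic form identifies \(H\)
  with \(H^\ast(X,\mathbb{C})\). Since \(H^1=0\), we have
  \(H^2=A^2\oplus B^2\). For \(\alpha\in A^2\) and \(\beta\in B^2\), the Fujiki
  relation \cite{fujiki} gives
  \[
    \binom{n}{a}\alpha^a\beta^b=(\alpha+\beta)^n
    =c\cdot q(\alpha+\beta)^{n/2}.
  \]
  Here \(c\neq0\), and \(q\) is a nondegenerate quadratic form of rank at least
  three, hence an irreducible polynomial. So \(q\) divides both \(\alpha^a\) and
  \(\beta^b\), viewed as nonconstant polynomials in disjoint sets of variables.
  This is impossible.
\end{proof}

\subsection{Hypersurfaces}

\begin{corollary}
  Let \(X\subset\mathbb{P}^{n+1}\) be a smooth hypersurface with \(n\geq1\).
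  Then \(\cD(X)\) is prime unless \(X\) is a quadric surface.
  \label{cor:hypersurfaces}
\end{corollary}

\begin{proof}
  Let \(d\) be the degree. If \(d=n+2\), use part (iv) of the Main Theorem.
  Otherwise, by part (ii), it is enough to decide when \(X\) is a nontrivial
  product. This does not happen for \(n=1\), nor for \(n\geq3\), where the
  Picard rank is one. If \(n=2\), then \(H^1(\cO_X)=0\), so the product must be
  \(\mathbb{P}^1\times\mathbb{P}^1\). Then \(d(d-4)^2=K_X^2=8\), and \(d=2\).
\end{proof}

\begin{remark}
  Let \(X=V(f\oplus g)\) be as in Section \ref{ssec:recognizing}, with
  \(m,n\geq2\) and \(d=m+n\). Then \(\cD[X/\mu_d]\) is a nontrivial tensor
  product, while \(\cD(X)\) is prime by Corollary \ref{cor:hypersurfaces}. So
  passing to the quotient by \(\mu_d\), as in \cite{lim}, is necessary for any
  factorization to exist.
\end{remark}

\end{document}
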